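\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dist}{\operatorname{dist}}
\begin{document}

\title{An $L\log L$ criterion for the compatibility\\ of random sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Winkler's compatibility problem, the scheduling of two random walks and the rough isometry of random subsets of the line are oriented percolation problems in which the edges depend on i.i.d.\ variables attached to the rows and to the columns. We find the optimal moment condition for percolation in such models. If $1/W$ is the conditional probability of passing a row or a column at a given place, then percolation occurs as soon as $\EE[W\log W]$ is smaller than a universal constant, and $w\log w$ cannot be replaced by any function of smaller order. The general theorem of Basu and Sly required moments of very high order. As consequences, we determine exactly which laws of runs allow a sparse renewal sequence to be compatible with a Bernoulli sequence, and we give a necessary and sufficient condition for two independent renewal sets to be roughly isometric.
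\end{abstract}

\textbf{Keywords:} compatibility of sequences, dependent percolation, rough isometry.

\section{Introduction}\label{I}

Let $\eta$ and $\xi$ be elements of $\{0,1\}^\NN$, endowed with the product topology. We use Winkler's notion of compatibility \cite{Wi} in the form given to it by Kesten, de Lima, Sidoravicius and Vares \cite{KLSV}.

\begin{definition}
The pair $(\eta,\xi)$ is compatible if some binary sequence is both a limit of sequences obtained from $\eta$ by deleting finitely many ones, and a limit of sequences obtained from $\xi$ by deleting finitely many zeroes.
\end{definition}

Winkler asked whether two independent Bernoulli sequences can be compatible with positive probability. G\'acs \cite{G1} proved that they can, and he solved the related problems of scheduling two random walks and of embedding one random sequence in another \cite{G2,G3}; see also \cite{BSS}. In \cite{KLSV} a deterministic $\eta$ with a fractal set of zeroes is shown to be compatible with a sparse Bernoulli sequence. Basu and Sly \cite{BS} proved a general theorem which covers compatibility and embedding. It also shows that two independent Poisson processes on the line are roughly isometric, as conjectured by Szegedy and Peled \cite{Pe}.

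The difficulty is the same in all these problems. Each sequence contains arbitrarily severe obstacles, and an obstacle can be passed only where the other sequence has a suitable rare pattern. The known proofs need the obstacles to be far rarer than these patterns. In \cite[Theorem 4]{BS}, the conditional probability $S$ that a given letter matches a random one must satisfy $\PP(S\le s)\le \epsilon s^{m+1}$ for $s$ not too close to $1$, with $m=60000$. The results of \cite{KSV,HSST} on oriented percolation with random layers also treat defects with sufficiently light tails. This leaves the following question.

\medskip
\noindent{\it Exactly how rare must the obstacles be?}
\medskip

Let $X=(X_i)_{i\in\ZZ}$, $Y=(Y_j)_{j\in\ZZ}$ and $(U_{ij})_{i,j\in\ZZ}$ be independent families of i.i.d.\ variables with values in arbitrary spaces. We call the $X_i$ and $Y_j$ \emph{letters}. The vertex $(i,j)$ of $\ZZ^2$ is entered by a diagonal edge from $(i-1,j-1)$, a horizontal edge from $(i-1,j)$ and a vertical edge from $(i,j-1)$. Their states $\omega^d_{ij},\omega^h_{ij},\omega^v_{ij}\in\{0,1\}$, where $1$ means open, are given by a fixed measurable function of $(X_i,Y_j,U_{ij})$.

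An oriented path is \emph{permitted} if its horizontal edges enter even columns and its vertical edges enter even rows. This keeps its slope between $1/2$ and $2$ at large scales. We say that \emph{percolation occurs} if there is an infinite open permitted path from the origin whose first edge is diagonal. Define weights $W_i,W'_j\ge1$ by
\[
\frac1{W_i}=\PP(\omega^d_{ij}=1\mid X_i)\,\PP(\omega^v_{ij}=1\mid X_i),\qquad
\frac1{W'_j}=\PP(\omega^d_{ij}=1\mid Y_j)\,\PP(\omega^h_{ij}=1\mid Y_j),
\]
and set
\[
\Lambda=\EE[W_0\log W_0]+\EE[W'_0\log W'_0].
\]
Our main theorem has no hypothesis other than the size of $\Lambda$.

\begin{theorem}\label{main}
There is a universal constant $C$ such that
\[
\PP(\text{percolation occurs})\ge 1-C\Lambda .
\]
If $\Lambda\le 1/C$, then also $\EE\big[1/\PP(\text{percolation occurs}\mid X)\big]\le C$.

The criterion is optimal: if $\Phi:[1,\infty)\to[0,\infty)$ is continuous, $\Phi(1)=0$ and $\Phi(w)=o(w\log w)$, then there are models with $\EE\Phi(W_0)+\EE\Phi(W_0')$ arbitrarily small in which percolation has probability zero.
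\end{theorem}

For Winkler's problem the same moment decides between the two phases, up to universal constants.

\begin{theorem}\label{compat}
Let $\eta$ be a Bernoulli sequence with $\PP(\eta_i=1)=q\in(0,1)$. Let $\xi=1^{b_1}0\,1^{b_2}0\cdots$ be independent of $\eta$, where the $b_i\ge0$ are i.i.d. Put $w=q^{-b_1}$ and $\Lambda_\xi=\EE[w\log(ew);\,b_1\ge1]$. For a universal constant $C$, the pair $(\eta,\xi)$ is compatible with probability at least $1-C\Lambda_\xi$, and with probability zero if $\Lambda_\xi>C$.

In particular, let $b_1$ have the law $(1-p)\delta_0+p\mu$, with $\mu$ a law on $\NN$. Then compatibility has positive probability for some $p>0$ if and only if
\[
\sum_{k\ge1} k\,q^{-k}\mu(k)<\infty .
\]
\end{theorem}

Two sets $\cA,\cB\subset\ZZ$ are \emph{roughly isometric} if there are a constant $C$ and a subset of $\cA\times\cB$, projecting onto both factors, any two of whose elements $(x,y),(x',y')$ satisfy
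\begin{equation}\label{ri}
|y-y'|\le C|x-x'|+C,\qquad |x-x'|\le C|y-y'|+C .
\end{equation}
This is equivalent to the usual definition. No monotonicity is required.

\begin{theorem}\label{rough}
Let $\cA,\cB\subset\ZZ_+$ be independent renewal sets starting at $0$. Let $F(t)$ and $G(t)$ be the probabilities that a gap of $\cA$, respectively of $\cB$, has length at least $t$, and suppose that both are positive for all $t$. If there is $C<\infty$ such that
\begin{equation}\label{crit}
F(Ct)\le \frac{G(t)}{\log(1/G(t))}\quad\text{and}\quad G(Ct)\le \frac{F(t)}{\log(1/F(t))}\qquad\text{for all large }t,
\end{equation}
then $\cA$ and $\cB$ are almost surely roughly isometric. Otherwise they are almost surely not roughly isometric.
\end{theorem}

For example, when $F=G$ the condition holds for $F(t)\asymp t^{-a\log\log t}$ with any $a>0$. It fails whenever $\log(1/F(t))=o(\log t\,\log\log t)$. The tails $e^{-t^a}$, $a>0$, give pairwise different rough isometry types.

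The moment in Theorem \ref{compat} is the one that decides the existence of a phase transition in the hierarchical Derrida--Retaux recursion; see \cite{CEGM} and \cite[Proposition 1.2]{HS}. The logarithm counts the scales at which two obstacles can combine into a worse one. We do not compute the universal constants, so our results give no numerical bounds on critical densities.

The proof of Theorem \ref{main} is self-contained. From \cite{BS} we take the idea of measuring an obstacle only through its conditional crossing probability. As in \cite{HSST} the scales are deterministic, and restarting the process from its edge is a classical device \cite{Du,Ku}. The main new point is that an isolated obstacle must be carried through arbitrarily many scales with a bounded total loss. A constant factor lost at each scale would cost a power of its weight.

Section \ref{II} reduces the theorem to an estimate on squares. Section \ref{III} controls the crossing of strips, and Section \ref{IV} completes the induction on the scale. Theorems \ref{compat} and \ref{rough} and the optimality statement are proved in Section \ref{V}. Two elementary lemmas are proved in the Appendix.

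\section{Percolation process}\label{II}

In Sections \ref{II}--\ref{IV} all paths are permitted, and $C,c$ denote positive universal constants that may change from line to line. They never depend on the parameters $K$ and $R$ introduced below. We may assume that $\Lambda$ is small. The hypotheses are symmetric under exchanging rows and columns, so every statement has a transposed version.

Intervals of columns have even endpoints. The letters of $[a,b]$ are $X_{a+1},\dots,X_b$, and $GG'$ denotes the union of adjacent intervals, with $G$ on the left. A dyadic number is a power of $2$, and a dyadic interval has the form $[k\ell,(k+1)\ell]$ with $\ell$ dyadic. We write $\PP_X$ for $\PP(\,\cdot\mid X)$.

Since $w-1\le w\log w$, we have $\EE W_0\le1+\Lambda$, and each edge is closed with probability at most $\Lambda$. If $\varepsilon_i$ is the $\PP_X$-probability that one of the three edges entering $(i,0)$ is closed, it follows that
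\begin{equation}\label{eps}
\EE[W_i\varepsilon_i]\le4\Lambda .
\end{equation}

\medskip
\noindent{\bf Good squares.} Give the point $(x,y)$ the coordinates
\[
t=x+y,\qquad \alpha=2x-y,\qquad \beta=2y-x=t-\alpha,
\]
and call $t$ the time. Along a path, neither $\alpha$ nor $\beta$ ever drops by more than $1$. We regard a path as the graph of a piecewise linear function $\alpha(t)$. Two paths \emph{cross} if these functions exchange their order. By planarity they then share a vertex, at which we may switch from one to the other.

\begin{definition}
A point $z\in\mathbb R^2$ is $(\ell,\mu)$-regular if there are two open paths, defined for the times $[t(z),t(z)+\ell]$, such that $\alpha(z)<\alpha<\alpha(z)+\mu\ell$ along the first and $\beta(z)<\beta<\beta(z)+\mu\ell$ along the second. They are called the steep and the flat guide of $z$.
\end{definition}

\begin{lemma}\label{steer}
(a) Let $\mu\le10^{-3}$, and let $f$ be piecewise linear on $[t_0,t_1]$ with slopes in $[50\mu,1-50\mu]$. If all points with $t\in[t_0,t_1]$ and $|\alpha-f(t)|\le10\mu\ell$ are $(\ell,\mu)$-regular, then some open path satisfies $|\alpha-f(t)|\le10\mu\ell$ throughout $[t_0,t_1]$.

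(b) Let $\pi$ be a path defined on $[s,s+\ell]$. There is an affine function $f$ on this interval, with slope $1/4$ or $3/4$ and with graph within distance $2\ell$ of $\pi(s)$, such that every path with $|\alpha-f|\le\ell/100$ on $[s,s+\ell]$ crosses $\pi$.
\end{lemma}

The proof is in the Appendix. We say that the path in (a) is \emph{steered} along $f$.

Fix $\lambda=10^{-3}$ and a large dyadic constant $\ell_0$. For dyadic $\ell\ge\ell_0$, an \emph{$\ell$-square} is a product of two dyadic intervals of length $\ell$. It is \emph{good} if all its points are $(\ell,\lambda)$-regular. This event depends only on the edges of the concentric square of side $3\ell$, and it holds if they are all open.

Let $\delta(\ell)$ be the probability that an $\ell$-square is not good. For a dyadic interval $J$ let $e(J)$ be the $\PP_X$-probability that a given $|J|$-square above $J$ is not good. It is a function of the letters of $J^\circ$, the concentric interval of length $3|J|$, and $\EE e(J)=\delta(|J|)$.

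For $x\ge1$ put
\[
\tau(x)=\frac{\Lambda}{(1+\log x)^2}+\sum_{W\in\{W_0,W_0'\}}\EE\Big[W\min\Big\{1,\frac{\log^2W}{(1+\log x)^2}\Big\}\Big].
\]
This function is nonincreasing. For $0<a\le1$ and $1\le m\le x$ it satisfies
\begin{equation}\label{tau1}
\tau(x^a)\le a^{-2}\tau(x),\qquad \tau(m)\le(1+\log(x/m))^2\,\tau(x),
\end{equation}
and
\begin{equation}\label{tau2}
\EE[W_0;\,W_0\ge x^a]\le Ca^{-2}\tau(x)\quad(x\ge2),\qquad \sum_{k\ge0}\tau(2^k)\le C\Lambda .
\end{equation}
The last bound, which comes from $\sum_k\min\{1,s^2/(1+k)^2\}\le Cs$, is where the $L\log L$ condition enters. From \eqref{tau1} we also get
\begin{equation}\label{tau3}
\sum_{m\le n,\ m\text{ dyadic}}\sqrt{\tau(m)m/n}\le C\sqrt{\tau(n)} .
\end{equation}

\begin{proposition}\label{squares}
There is a universal $K$ such that, if $\Lambda$ is small enough, then for every $n$
\begin{equation}\tag{$H_n$}
\delta(\ell)\le K\tau(\ell)\quad\text{for all dyadic }\ell\in[\ell_0,n].
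\end{equation}
\end{proposition}

\medskip
\noindent{\bf Connections.} For $G=[a,b]$ write $(a,j)\to(b,j')$ if these vertices are joined by an open path whose first edge is diagonal. This event involves only the columns in $(a,b]$ and the rows in $(j,j']$, and it forces $|G|/2\le j'-j\le2|G|$. A path that passes an even column leaves it by a diagonal edge. Hence any open path across the strip above $G$ contains such a connection. Define
\begin{gather*}
p_G(j,j')=\PP_X\big((a,j)\to(b,j')\big),\\
u^+(G)=\min_j\PP_X\big(\exists j':(a,j)\to(b,j')\big),\qquad
u^-(G)=\min_{j'}\PP_X\big(\exists j:(a,j)\to(b,j')\big).
\end{gather*}
The model is invariant under even shifts of the rows, so each minimum is over two parities. For an empty interval put $u^\pm=1$.

For even $a$, let $\cW^+(a)$ be the family of dyadic intervals $J$ to the right of $a$ with
\[
|J|\ge\ell_0,\qquad 200|J|\le\dist(a,J)\le10^4|J|,
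\]
and define $\cW^-(a)$ in the same way on the left. These families contain boundedly many intervals of each length. With $L=10^5\ell_0$, put
\begin{gather*}
\varepsilon^+(a)=\sum_{a<i\le a+L}\varepsilon_i,\qquad \varepsilon^-(a)=\sum_{a-L<i\le a}\varepsilon_i,\\
\rho^\pm(a,n)=\varepsilon^\pm(a)+\sum_{J\in\cW^\pm(a),\,|J|\le n}e(J).
\end{gather*}

\begin{lemma}\label{whitney}
Let $G=[a,b]$.

(a) $1-u^+(G)\le C\rho^+(a,|G|/100)$ and $1-u^-(G)\le C\rho^-(b,|G|/100)$.

(b) If $|G|\ge4L$ and $\big|j'-j-|G|\big|\le|G|/10$, then
\[
1-p_G(j,j')\le C\Big(\varepsilon^+(a)+\varepsilon^-(b)+\sum_Je(J)\Big).
\]
The sum is over those $J\subset G$ in $\cW^+(a)\cup\cW^-(b)$ that are at distance at least $200|J|$ from both $a$ and $b$.
\end{lemma}

\begin{proof}
We start with (b). Let $f$ be the affine function whose graph joins $(a,j)$ to $(b,j')$, and measure time so that its domain is $[0,T]$. Its slope lies in $[0.42,0.58]$. Let $0=t_0<\dots<t_m=T$ consist of $0$, $T$, and those of the times $2^{-i}T$ and $T-2^{-i}T$, $i\ge1$, that are at distance at least $4000\ell_0$ from $\{0,T\}$. Write $s_k=\dist(t_k,\{0,T\})$.

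For $0<k<m$ let $f_k$ be the function on $[t_{k-1},t_{k+1}]$ which equals $f$ at the endpoints, equals $f-s_k/20$ at $t_k$, and is affine in between. Its slopes lie in $[0.32,0.68]$. The functions $f_k$ and $f_{k+1}$ exchange their order between $t_k$ and $t_{k+1}$, with margins $s_k/20$ and $s_{k+1}/20$.

For $1<k<m-1$ choose the dyadic $\ell$ with $2000\ell\le s_k<4000\ell$. If boundedly many $\ell$-squares are good, we can steer along $f_k$. The graph of $f_k$ is at horizontal distance at least $440\ell$ from both ends of $G$, and at most $4500\ell$ from one of them. So these squares lie above intervals that occur in the sum.

If all edges in an $L\times2L$ rectangle at each end are open, there are paths within bounded distance of $f_1$ and of $f_{m-1}$, the first leaving $(a,j)$ diagonally and the second ending at $(b,j')$. Consecutive paths cross, so $(a,j)\to(b,j')$. A union bound gives (b).

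For (a), use the same construction along a half-line of slope $1/2$, with $t_k=2^k\cdot4000\ell_0$ for $k\ge1$. The strip has been crossed by time $3|G|$, so only squares of side at most $|G|/100$ are needed.
\end{proof}

\section{Crossing of strips}\label{III}

We attach two weights to an interval. The first measures how many vertices on the right side are reached from one vertex on the left side:
\[
\gamma(G)=\min_{j}\min_{r\in\{0,1\}}\sum_{j'\equiv r\ (\mathrm{mod}\ 2)}p_G(j,j'),\qquad B(G)=\frac{|G|}{\gamma(G)} .
\]
By shift invariance, exchanging the roles of $j$ and $j'$ does not change $\gamma$.

The second measures the number of rows needed to find a crossing. For $I=[a,b]$, let $S(I)$ be the set of $j$ such that $(a,j)\to(b,j')$ for some $j'$. Put
\[
Q_I(m)=\PP_X\big(S(I)\cap[0,m)\ne\emptyset\big),\quad Q(I)=Q_I(|I|),\quad v(I)=\frac1{Q(I)},\quad V(I)=\frac{|I|}{Q(I)} .
\]
All these quantities are functions of the letters of the interval.

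Consider the diagonal path, with at most one vertical edge inserted to adjust the parity. Its edges enter different rows, so
\begin{equation}\label{crude}
u^\pm(G),\ \gamma(G),\ Q(G)\ \ge\ \prod_{a<i\le b}W_i^{-1}\qquad(G=[a,b]).
\end{equation}
Also $Q\ge u^+$ and $1/u^\pm\le3B$. The event $j\in S(I)$ involves only the rows in $(j,j+2|I|]$. Hence, for even $m\ge|I|$,
\begin{equation}\label{window}
1-(1-Q(I))^{\lceil m/4|I|\rceil}\le Q_I(m)\le \frac{2m}{V(I)},\qquad Q_I(m)\ge c\min\Big\{1,\frac m{V(I)}\Big\}.
\end{equation}

\begin{lemma}\label{rules}
The following inequalities hold for almost every $X$.
\begin{enumerate}
\item[(a)] If $I'\subset I$, then $V(I')\le6V(I)$.
\item[(b)] $u^\pm(GG')\ge u^\pm(G)u^\pm(G')$, and $\gamma(GG')\ge\max\{u^+(G)\gamma(G'),\,\gamma(G)u^-(G')\}$.
\item[(c)] If $I=GI'G'$, then $\displaystyle V(I)\le\frac{C\max\{|I|,V(I')\}}{u^-(G)u^+(G')}$.
\item[(d)] Both $u^+(GZ)$ and $u^-(ZG)$ are at least $\dfrac{\gamma(G)Q(Z)}{16(|G|+|Z|)}$.
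\end{enumerate}
\end{lemma}

\begin{proof}
We work under $\PP_X$, where different rows are independent.

(a) A crossing of $I$ that starts in $[0,|I|)$ contains a crossing of $I'$ that starts in $[0,3|I|)$. Now apply \eqref{window}.

(b) The event that $h$ is the lowest row reached on the common side of $G$ and $G'$ involves only rows up to $h$. It is therefore independent of the connections that leave from row $h$. This gives the bounds involving $u^+$. For those involving $u^-$, use instead the highest row of the common side from which the target is reached.

(c) Let $n=|I|$. Splitting according to the lowest row reached at the right side of $I'$ from the rows $[0,n)$ gives $Q_{I'G'}(n)\ge Q_{I'}(n)u^+(G')$. Splitting according to the largest element of $S(I'G')\cap[0,n)$ then gives
\[
3Q(I)\ge\PP_X\big(S(I)\cap[-2n,n)\ne\emptyset\big)\ge u^-(G)\,Q_{I'}(n)\,u^+(G').
\]
Conclude by \eqref{window}.

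(d) Let $m=4(|G|+|Z|)$ and $\theta=Q(Z)/2\le1/2$. For some parity $r$, the elements of $S(Z)$ of parity $r$ meet $[0,m)$ with probability at least $\theta$. Thin them independently to a set $S'$ that meets $[0,m)$ with probability exactly $\theta$. Put
\[
g=\PP_X\big(r\in S',\ S'\cap(r,r+m]=\emptyset\big).
\]
With probability $\theta(1-\theta)\ge\theta/2$, the set $S'$ meets $[0,m)$ and misses $[2m,3m)$. Its largest element $h$ below $2m$ then satisfies $h\ge0$ and $S'\cap(h,h+m]=\emptyset$. There are $m$ possible values of $h$, so $mg\ge\theta/2$.

Now start from row $j$ on the left side of $G$. For $h\in[j,j+2|G|]$ of parity $r$, consider the event that $h$ is the largest element of $S'$ below $j+m$. These events are disjoint, each has probability at least $g$, and each involves only rows above $h$. Hence the strip above $GZ$ is crossed from row $j$ with probability at least
\[
g\sum_{h\equiv r}p_G(j,h)\ge\frac{\gamma(G)Q(Z)}{4m}.
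\]
For $u^-(ZG)$ reverse the order of the rows, and replace $S(Z)$ by the set of rows at which crossings of $Z$ end. This set meets $[0,m)$ with probability at least $Q(Z)$.
\end{proof}

The next proposition is the core of the proof. The constant in \eqref{Vtail} does not depend on $K$, and this is what will close the induction in Section \ref{IV}.

\begin{proposition}\label{strips}
There are universal constants $B_0,C_0,C_1$ with the following property. Suppose that $K\ge C_1$, that $K^2\Lambda$ is small enough, and that $(H_n)$ holds. Then for every interval $I$ with $|I|\le n$,
\begin{gather}
\EE B(I)\le B_0,\label{Bmean}\\
\EE[V(I);\,V(I)\ge x]\le C_1|I|\,\tau(x)\qquad\text{for all }x\ge C_0|I|.\label{Vtail}
\end{gather}
\end{proposition}

\begin{proof}
We use induction on the length. So we may assume that $|I|=n$ and that both bounds hold for all shorter intervals. The constants $C$ below do not depend on $C_1$, which we bound by $K$ whenever it occurs.

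Call $\psi\in[0,1]$ a \emph{test} on an interval $Z$, with $|Z|<n$, if it is a function of the letters of $Z$ and $\EE\psi\le CK\tau(|Z|)$. For example, $e(J)$ is a test on $J^\circ$ if $3|J|<n$. Splitting according to whether $v(Z)\ge C_0$ and using \eqref{Vtail}, we find that every test satisfies
\begin{equation}\label{test}
\EE[\psi\,v(Z)]\le CK\tau(|Z|).
\end{equation}

\medskip
\noindent{\it Step 1: proof of \eqref{Bmean}.} Take $B_0=8L$. If $n<4L$, the bound follows from \eqref{crude}. Otherwise let $I=[a,b]$, and let $\rho$ be the right side in Lemma \ref{whitney}(b). Then $\gamma(I)\ge(1-\rho)n/20$, that is,
\[
B(I)\le20+\rho B(I).
\]
Consider a term $e(J)$ of $\rho$ with $J\in\cW^+(a)$, and write $I=GJ^\circ G'$. Here $|G|$ is comparable to $|J|$ and $|G'|\ge cn$. By Lemma \ref{rules}(b),(d),
\[
B(I)\le C\,B(G)\,v(J^\circ)\,B(G').
\]
The three factors depend on disjoint sets of letters. So \eqref{test} gives $\EE[e(J)B(I)]\le CK\tau(|J|)$.

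For the term $\varepsilon^+(a)$, cut off the first $L$ letters. Lemma \ref{rules}(b), \eqref{crude} and \eqref{eps} give $\EE[\varepsilon^+(a)B(I)]\le C\Lambda$. The terms at the right end are symmetric. By \eqref{tau2},
\[
\EE B(I)\le20+CK\Lambda\le B_0 .
\]
Cutting into pieces and using Lemma \ref{rules}(b), we deduce that for every fixed $a'$
\begin{equation}\label{flank}
\EE B(G)+\EE[1/u^\pm(G)]\le C(a')\qquad\text{whenever }|G|\le a'n .
\end{equation}

\medskip
\noindent{\it Step 2: short intervals.} Let $I'$ have length bounded by a constant, and let $x\ge2$ and $y\ge\max\{2|I'|,cx\}$. If $V(I')\ge y$, then by \eqref{crude} the product of the $W_i$ over $I'$ is at least $\max\{2,cx/|I'|\}$. So one factor is at least $x^{c'}$, for a constant $c'>0$. By \eqref{crude} and \eqref{tau2},
\begin{equation}\label{short}
\EE[V(I');\,V(I')\ge y]\le C\tau(x).
\end{equation}
Put $A=10^7$. This proves \eqref{Vtail} when $n\le A\ell_0$. From now on $n>A\ell_0$, and $\ell^*$ is the dyadic number in $[n/A,2n/A)$. We consider only dyadic intervals $J$ within distance $n$ of $I$ and with $\ell_0\le|J|\le\ell^*$, unless stated otherwise.

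\medskip
\noindent{\it Step 3: free intervals.} Let $\widehat J$ be the interval concentric with $J$ of length $41|J|$. Let $J^-$ and $J^+$ be its first and last subintervals of length $|J|$. Put $c_0=1/(4C)$, with $C$ as in Lemma \ref{whitney}(a).

We call $J$ \emph{free} if there are even $a^\pm\in J^\pm$ with $\rho^\pm(a^\pm,n/50)\le2c_0$. In that case
\[
u^-([a^--2n,a^-])\ge1/2,\qquad u^+([a^+,a^++2n])\ge1/2 .
\]
By Lemma \ref{rules}(a),(c) it follows that $V(I)\le C_2\max\{n,V(\widehat J)\}$ for a universal $C_2\ge1$. We take $C_0=4C_2$ and fix $x\ge C_0n$. Then
\begin{equation}\label{free}
V(I)\ge x\ \text{ and $J$ free}\quad\Longrightarrow\quad V(\widehat J)\ge V(I)/C_2\ge x/C_2\ge4n .
\end{equation}
The loss in \eqref{free} does not depend on the number of scales between $J$ and $I$.

For a dyadic $J'$ of length $\ell\in[\ell_0,\ell^*]$, let $\varphi^\pm(J')$ be the indicator that $\rho^\pm(a,\ell/2)>c_0$ for all even $a\in J'$. It depends on an interval of length $2\cdot10^5\ell$ which starts at $J'$ and extends to the right for $\varphi^+$, and to the left for $\varphi^-$. We claim that it is a test on this interval.

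The average of $\rho^\pm(a,\ell/2)$ over the even $a\in J'$ has mean at most $CK\Lambda\le c_0/2$. The contribution of the intervals of length $m$ to $\rho^\pm(a,\ell/2)$ is bounded, has mean at most $CK\tau(m)$, and depends on letters within distance $Cm$ of $a$. So its average over $a$ has variance at most $CK\tau(m)m/\ell$. The term $\varepsilon^\pm(a)$ obeys the same bound with $m=\ell_0$. By Minkowski's inequality and \eqref{tau3}, the whole average has variance at most $CK\tau(\ell)$. Chebyshev's inequality proves the claim.

\medskip
\noindent{\it Step 4: marked intervals.} For each $J$, of length $\ell$, we define an event ``$J$ is marked'', depending on the letters of $J^\circ$, so that the following hold.
\begin{enumerate}
\item[(M1)] $\EE[V(J^\circ);\,J\text{ marked}]\le CK\ell\,\tau(x)$.
\item[(M2)] If $\ell\le|I'|\le\min\{A\ell,n\}$ and $V(I')\ge x/C_2$, then some marked $J$ of length $\ell$ lies within distance $\ell$ of $I'$.
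\end{enumerate}
Put $z=x^{1/(10A)}$ and $C_3=6C_0(A+2)$.

Suppose first that $z\ge C_3\ell$. Mark $J$ if $V(J)\ge z$, or if one of its first two letters has $W_i\ge z$. By \eqref{Vtail}, \eqref{tau1} and \eqref{tau2}, this has probability at most $CK\ell\tau(x)/z$. Since
\[
\EE[V(J^\circ);\,J\text{ marked}]\le z\,\PP(J\text{ marked})+\EE[V(J^\circ);\,V(J^\circ)\ge z],
\]
(M1) follows. If $J$ is not marked, write $J=GZ$ with $|G|=2$. Then \eqref{crude} and Lemma \ref{rules}(a),(d) give $u^+(J)\ge z^{-3}/192\ge z^{-4}$. If $I'$ is covered by at most $A+2$ unmarked intervals, we obtain
\[
V(I')\le6(A+2)\ell\,z^{4(A+2)}<x/C_2 .
\]
This proves (M2).

Suppose now that $z<C_3\ell$. Then $\tau(\ell)\le C\tau(x)$ by \eqref{tau1}. Mark $J$ if $e(J)\ge c_1$, where $c_1$ is a small constant. The indicator of this event is a test on $J^\circ$, so (M1) follows from \eqref{test}. If no interval within distance $\ell$ of $I'$ is marked, then with $\PP_X$-probability at least $1/2$ we can steer diagonally across $I'$, starting near row $\ell/2$. Thus $V(I')\le2n<x/C_2$, which proves (M2).

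\medskip
\noindent{\it Step 5: descent.} Suppose that $V(I)\ge x$. By (M2), choose a marked $J_0$ of length $\ell^*$ within distance $\ell^*$ of $I$. As long as $J_k$ is free and longer than $\ell_0$, use \eqref{free} and (M2) to choose a marked $J_{k+1}$ of length $|J_k|/2$ within distance $|J_{k+1}|$ of $\widehat J_k$. Let $J_m$ be the last interval chosen. For $k\le m$, all of $\widehat J_m$ lies within distance $42|J_k|$ of $J_k$.

Let $\mathcal T(J)$ consist of the tests $\varphi^+(J^+)$ and $\varphi^-(J^-)$, together with the $e(J')$ for all dyadic $J'$ such that
\[
|J|\le|J'|\le\min\{A|J|,n/50\},\qquad150|J'|\le\dist(J,J')\le2\cdot10^4|J'| .
\]
There are boundedly many of these tests. Each is a test on an interval $Z$ that is separated from $J^\circ$ by a gap $G$, with $|Z|$ and $|G|$ comparable to $|J|$.

Let $J^*$ be the interval concentric with $J$ of length $A'|J|$. The odd constant $A'$ is chosen so large that $J^*$ contains all these $Z$, that $J_0^*\supset I$, and that $J_k^*\supset\widehat J_{k-1}$. By \eqref{free} and Lemma \ref{rules}(a),
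\begin{equation}\label{star}
V(I)\le CV(J_k^*)\qquad\text{for all }k\le m .
\end{equation}

If $J_m$ is free, it has length $\ell_0$ and \eqref{free} applies to it. Suppose that it is not free, say on the right. Then either $\varphi^+(J_m^+)=1$, or some $a\in J_m^+$ has $\rho^+(a,|J_m|/2)\le c_0$. In the second case,
\[
\sum_{J'\in\cW^+(a),\ |J_m|\le|J'|\le n/50}e(J')>c_0 .
\]
Each term of this sum belongs to $\mathcal T(J_k)$, where $|J_k|=\min\{|J'|,\ell^*\}$. So in both cases $\sum_{k\le m}\sum_{\psi\in\mathcal T(J_k)}\psi\ge c$. Together with \eqref{star} this yields
\begin{align}
V(I)\one\{V(I)\ge x\}\ \le\ &C_2\sum_{|J|=\ell_0}V(\widehat J)\,\one\{V(\widehat J)\ge x/C_2\}\notag\\
&+C\sum_J\sum_{\psi\in\mathcal T(J)}\psi\,\one\{J\text{ marked}\}\,V(J^*).\label{key}
\end{align}

By \eqref{short}, the first sum has mean at most $Cn\tau(x)$. For a term of the second sum, suppose that $Z$ lies to the right of $J$, the other case being symmetric. Write $J^*=G^-J^\circ GZG^+$. Lemma \ref{rules}(b),(c),(d) gives
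\[
V(J^*)\le C\,\frac1{u^-(G^-)}\;V(J^\circ)\;B(G)\;v(Z)\;\frac1{u^+(G^+)} .
\]
The five factors depend on disjoint sets of letters. By \eqref{flank}, (M1) and \eqref{test}, the term has mean at most $CK^2|J|\,\tau(x)\,\tau(|J|)$. There are at most $Cn/\ell$ intervals $J$ of length $\ell$. Summing over $\ell$ with \eqref{tau2}, we get
\[
\EE[V(I);\,V(I)\ge x]\le(C+CK^2\Lambda)\,n\,\tau(x).
\]
This is \eqref{Vtail}, with a universal $C_1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{IV}

To build guides at a large scale we need guides of better slope at a smaller scale. We first show that these follow from $(H_n)$, at the price of a constant factor in the probability.

For even $m>0$, let $h(m)$ be the lowest row $j$ such that $(0,j_0)\to(m,j)$ for some $j_0\ge0$. Set $h(0)=0$. By \eqref{crude}, $h(m)$ is almost surely finite, and $h(m')-h(m)\ge(m'-m)/2$ for $m'>m$.

\begin{lemma}\label{edge}
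Fix $\kappa>0$. Let $n\ge64\ell_0$ be dyadic, and suppose that $(H_n)$ holds, that $K\ge1$, and that $K\Lambda$ is small enough in terms of $\kappa$. Then
\[
\PP\big(h(n)>(1/2+\kappa)n\big)\le C\kappa^{-2}K\tau(n).
\]
\end{lemma}

\begin{proof}
Put $z_m=(m,h(m))$. Let $\cF_m$ be generated by $h(m)$ and the variables $X_i,Y_j,U_{ij}$ with $i\le m$ and $j\le h(m)$. These $\sigma$-fields increase with $m$. Given $\cF_m$, the variables with $i>m$ and $j>h(m)$ have their original law.

For each dyadic $\ell\in[32\ell_0,n]$, divide $[0,n]$ into blocks of length $\ell$. A block of length $32\ell_0$ is \emph{wild} if $h$ increases over it by more than $\ell/2$. A longer block is \emph{wild} if $h$ increases over it by more than $4\ell$. Let $N_\ell$ be the number of wild blocks of length $\ell$.

If $[0,n]$ is not wild, then
\begin{equation}\label{excess}
h(n)-n/2\le8\sum_{\ell<n}\ell N_\ell .
\end{equation}
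This follows by induction on the length of a block that is not wild. If one of its halves, of length $\ell$, is wild, then the increase over the block is at most $8\ell$. Otherwise we add the bounds for the two halves.

We claim that there are random variables $M_\ell$ with
\begin{equation}\label{count}
N_\ell\le CK\tau(\ell)n/\ell+M_\ell,\qquad\EE M_\ell^2\le CK\tau(\ell)n/\ell .
\end{equation}
For $\ell=32\ell_0$, each block is wild with conditional probability at most $C\Lambda$, given the past. So we may take a martingale for $M_\ell$.

Let $\ell\ge64\ell_0$, and let $\chi_k$ be the indicator that the $k$-th block is wild. For $k\ge1$, let $E_k$ be the indicator that some $(\ell/64)$-square meeting $z_{(k-1)\ell}+[\ell/4,9\ell]^2$ is not good. Then $E_k$ is $\cF_{(k+19)\ell}$-measurable, and
\[
\EE[E_k\mid\cF_{(k-1)\ell}]\le CK\tau(\ell).
\]
Suppose that $\chi_k=E_k=0$. Then $z_{k\ell}-z_{(k-1)\ell}$ lies in $\{\ell\}\times[\ell/2,4\ell]$. Apply Lemma \ref{steer}(b) to the last $\ell/64$ units of time of a path that reaches $z_{k\ell}$. Extend the resulting function with slope $1/2$, and steer along it. This reaches column $(k+1)\ell$ below row $h(k\ell)+4\ell$, so $\chi_{k+1}=0$. We have shown that
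\[
\chi_{k+1}\le E_k+\chi_k\chi_{k+1}.
\]
Steering diagonally across the first block shows that $\EE\chi_1\le CK\tau(\ell)$. Moreover $\EE[\chi_{k+1}\mid\cF_{k\ell}]\le1/2$. Indeed, by Lemma \ref{whitney}(a), the next block is crossed from $z_{k\ell}$ itself with conditional probability at least $1-CK\Lambda$. Therefore
\[
N_\ell\le2\chi_1+2\sum_kE_k+2\sum_k\chi_k\big(\chi_{k+1}-\EE[\chi_{k+1}\mid\cF_{k\ell}]\big).
\]
The last sum is a martingale. Taking expectations gives $\EE N_\ell\le CK\tau(\ell)n/\ell$, and the second moment of the martingale is at most $\EE N_\ell$. The variables $E_k-\EE[E_k\mid\cF_{(k-1)\ell}]$ are orthogonal when their indices differ by at least $20$. This proves \eqref{count}.

Insert \eqref{count} in \eqref{excess} and divide by $n$. The deterministic terms add up to at most $CK\Lambda\le\kappa/2$. By \eqref{tau3}, the random terms have $L^2$ norm at most $C\sqrt{K\tau(n)}$. Finally, $[0,n]$ is wild with probability at most $CK\tau(n)$. Chebyshev's inequality completes the proof.
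\end{proof}

Put $\lambda'=\lambda/1000$, and call an $n$-square \emph{very good} if all its points are $(n,\lambda')$-regular. Under the hypotheses of Lemma \ref{edge} with $\kappa=\lambda'/5$, and for $n$ larger than a constant $n_1$,
\begin{equation}\label{verygood}
\PP(\text{a given $n$-square is not very good})\le CK\tau(n).
\end{equation}
To see this, choose a bounded set of points with even coordinates such that, for each $z$ in the square, one of them, $z_0$, satisfies
\[
t(z)-t(z_0)\in[n/8,n/4],\qquad\beta(z_0)-\beta(z)\in[\kappa n,2\kappa n].
\]
If the translate of the event $h(n)\le(1/2+\kappa)n$ by $z_0$ occurs, the corresponding path has $\beta-\beta(z_0)\in[-1,2\kappa n+1]$. It contains a flat guide of $z$. Steep guides are obtained by transposition.

\medskip
\noindent{\it Proof of Proposition \ref{squares}.} Let $R$ be a large dyadic number, to be fixed below. We have $\delta(N)\le CN^2\Lambda$. So $(H_{Rn_1})$ holds if $K$ is large enough in terms of $R$.

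Let $N=Rn$ with $n>n_1$ dyadic, and assume $(H_{N/2})$. Put $m=2^{-17}N$. Inside the box $[-11N,11N]^2$ consider the following two events.
\begin{enumerate}
\item[(E1)] Two $n$-squares are not very good, and both their columns and their rows are at least three squares apart.
\item[(E2)] For some $I$ of length $32n$ with endpoints in $n\ZZ$, the set $S(I)$ misses some window $[km,(k+1)m)$; or the transposed event occurs.
\end{enumerate}
We show that $[0,N]^2$ is good if neither occurs.

If (E1) fails, the squares that are not very good lie in seven consecutive columns of squares, or in seven consecutive rows. Indeed, suppose that two of them have column indices differing by more than $6$. Their row indices then differ by at most $2$. Any other such square is at least three columns away from one of the two, hence at most two rows away from it.

By symmetry assume that they lie in seven consecutive columns. Let $I$ be an interval of length $32n$, with endpoints in $n\ZZ$, that contains these columns with a margin of at least $12n$ on each side. Fix $z\in[0,N]^2$. We look for a path that runs through the band
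\[
\beta(z)<\beta<\beta(z)+\lambda N,\qquad t(z)\le t\le t(z)+N .
\]
If the band misses the strip above $I$, we steer from its middle with slope $1-50\lambda'$. Along the way $\beta$ changes by at most $\lambda N/10$.

Otherwise, since (E2) fails, there is a crossing $\pi$ of $I$ along which $\beta$ stays within $\lambda N/10$ of $\beta(z)+\lambda N/2$, provided that $R$ is large. Apply Lemma \ref{steer}(b) to the first $n$ and to the last $n$ units of time of $\pi$. Extend the first function backwards and the second forwards, with slope $1-50\lambda'$, until the times $[t(z),t(z)+N]$ are covered. This takes at most $3N$ units of time, during which $\beta$ changes by at most $\lambda N/5$. Both graphs stay away from the seven columns, so we can steer along them. Switching at the two crossings with $\pi$ gives a flat guide of $z$. The same argument, with $\alpha$ in place of $\beta$, gives a steep guide.

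It remains to estimate the two events. The two squares in (E1) depend on disjoint rows and disjoint columns. By \eqref{verygood} and \eqref{tau2},
\[
\PP(\mathrm{E1})\le CR^4K^2\tau(n)^2\le CR^4K^2\Lambda\,\tau(n).
\]
In (E2) there are at most $CR$ choices of the interval and the window. Steering diagonally shows that $\EE[1-Q(I)]\le C\delta(n)$. By \eqref{window} and \eqref{Vtail}, each choice has probability at most
\begin{align*}
\EE\big[(1-Q(I))^{cR}\big]&\le(1-1/C_0)^{cR-1}\,\EE[1-Q(I)]+\PP\big(V(I)\ge C_0|I|\big)\\
&\le Ce^{-c'R}K\tau(n)+C_1\tau(n).
\end{align*}
With \eqref{tau1} we conclude that
\[
\delta(N)\le C(1+\log R)^2\big(R^4K^2\Lambda+Re^{-c'R}K+R\big)\,\tau(N).
\]
First choose $R$ so that the middle term contributes at most $K\tau(N)/3$. Then choose $K\ge C_1$ so that the same holds for the last term, and so that $(H_{Rn_1})$ holds. Finally take $\Lambda$ small enough for the first term, and for Proposition \ref{strips} and Lemma \ref{edge}. This gives $(H_N)$. \qed

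\medskip
\noindent{\it Proof of the bounds in Theorem \ref{main}.} By K\"onig's lemma,
\[
\PP_X(\text{percolation occurs})\ge\limsup_{n\to\infty}u^+([0,2n]).
\]
For small $\Lambda$, Lemma \ref{whitney}(a), Proposition \ref{squares} and \eqref{tau2} give $\EE u^+([0,2n])\ge1-C\Lambda$ for all $n$. Proposition \ref{strips} gives $\EE[1/u^+([0,2n])]\le3B_0$. Both bounds now follow from Fatou's lemma. If $\Lambda$ is not small, the first bound is trivial once $C$ is large. \qed

\section{Proof of Theorems \ref{compat} and \ref{rough}}\label{V}

The negative results rest on one lemma, which is proved in the Appendix. Consider an i.i.d.\ sequence, a bounded stopping time $T\ge1$ for it, and a bounded function $\Theta$ of its first $T$ terms with values in $\{0\}\cup[1,\infty)$. Start after the $N$-th term and apply this rule repeatedly. This cuts the rest of the sequence into consecutive \emph{links}, with lengths $T_k(N)$ and values $\Theta_k(N)$.

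\begin{lemma}\label{links}
If $\EE\Theta>1$, then almost surely
\[
\limsup_{N\to\infty}\ \sup_m\ \frac1N\prod_{k\le m}\Theta_k(N)=\infty .
\]
\end{lemma}

\begin{lemma}\label{chain}
Let $w_i\ge1$ be i.i.d.\ with $\EE[w_1\log w_1]>8e^8$. Then almost surely
\[
\inf\ \prod_{k=1}^m\frac{3(i_k-i_{k-1})}{w_{i_k}}=0,
\]
where the infimum is over $m\ge1$ and $0=i_0<i_1<\dots<i_m$ with all $w_{i_k}>1$.
\end{lemma}

\begin{proof}
By truncation we may assume that $w=w_1$ is bounded. We have $\EE[w\log w]\ge8\,\EE w$. This follows from Jensen's inequality if $\EE w\ge e^8$, and from the hypothesis otherwise.

Retain each index independently with probability $1/\EE w$. Let $T$ be the first retained $d$ with $w_d\ge3d$, and put $\Theta=w_T/(3T)$. If there is no such $d$, stop at a fixed time beyond the bound on $w$ and put $\Theta=0$. The probability that such a $d$ exists is at most $\sum_d\PP(w\ge3d)/\EE w\le1/3$. Hence
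\[
\EE\Theta\ge\frac1{6\,\EE w}\,\EE\Big[w\sum_{d\le w/3}\frac1d\Big]\ge\frac{8-\log3}6>1 .
\]
Taking for $i_k$ the end of the $k$-th link after $N$, the product in the statement is at most $(N+1)/\prod_{k\le m}\Theta_k(N)$. Apply Lemma \ref{links}.
\end{proof}

\medskip
\noindent{\it Proof of the optimality in Theorem \ref{main}.} Let $X_i\ge1$, and let $Y_j$ be uniform on $[0,1]$. The diagonal edge entering $(i,j)$ is open if $Y_j\le1/X_i$, the horizontal edge is open if $X_i=1$, and the vertical edge is always open. Then $W_i=X_i$ and $W'_j\le\PP(X_0=1)^{-2}$.

A permitted open path from the origin enters columns $i_1<\dots<i_m$ with $X_{i_k}>1$ by diagonal edges, in distinct rows. Given the previous row, there are at most $3(i_k-i_{k-1})$ choices for the $k$-th. So the $\PP_X$-probability of percolation is at most the product in Lemma \ref{chain}, with $w_i=X_i$. It vanishes almost surely if $\EE[X_0\log X_0]=\infty$.

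Given $\Phi$, there is a law with this property under which $\Phi$ is integrable. Mixing it with the point mass at $1$ makes $\EE\Phi(W_0)+\EE\Phi(W_0')$ as small as we wish. \qed

\medskip
\noindent{\it Proof of Theorem \ref{compat}.} Write $\eta=1^{a_1}0\,1^{a_2}0\cdots$, so that the $a_j$ are i.i.d.\ with $\PP(a_j\ge k)=q^k$. Think of the $b_i$ as items and of the $a_j$ as capacities of bins. A \emph{packing} divides the items into consecutive nonempty groups, the $j$-th of which has sum at most $a_j$. A packing of all the items into all the bins makes $(\eta,\xi)$ compatible. Conversely, compatibility gives, for each $j$, a packing of an initial segment of the items into the first $j$ bins.

For the lower bound we may assume $\Lambda_\xi\le1/2$. Cut the sequence of items after every second item of size zero, and let the $X_i$ be the resulting words. Let $Y_j=a_j$. The edges entering $(i,j)$ are defined as follows.
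\begin{itemize}
\item The diagonal edge is open if the sum of $X_i$ is at most $a_j$. It puts the word $X_i$ into the new bin $j$.
\item The horizontal edge is open if $X_i=(0,0)$. It adds the word $X_i$ to the current bin $j$.
\item The vertical edge is always open. It moves the last item of $X_i$, which has size zero, to the new bin $j$.
\end{itemize}
A permitted path has no two consecutive vertical edges, so no bin is left empty. Thus percolation gives a packing.

Here $W_i$ is the product of the $q^{-b}$ over the items $b$ of $X_i$. Put $m_0=\EE[w;\,b_1\ge1]\le\Lambda_\xi$ and $m_1=\EE[w\log w]\le\Lambda_\xi$. The product $\Pi$ over the items up to the first zero satisfies
\[
\EE\Pi\le\frac1{1-m_0}\le2,\qquad\EE[\Pi\log\Pi]\le\frac{m_1}{(1-m_0)^2}\le4\Lambda_\xi .
\]
Since $W_i$ is a product of two independent copies of $\Pi$, we get $\EE[W_0\log W_0]\le16\Lambda_\xi$. Also $W'_j\le\PP(b_1=0)^{-4}\le(1-\Lambda_\xi)^{-4}$. Hence $\Lambda\le C\Lambda_\xi$, and Theorem \ref{main} applies.

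For the converse, fix items $i_1<\dots<i_m$ and put $i_0=0$. In a packing, given the bin of the previous chosen item, there are at most $i_k-i_{k-1}+1$ choices for the bin of item $i_k$. For any assignment, the chosen items fit into their bins with probability $\prod_kq^{b_{i_k}}$, also when some of them share a bin. So the conditional probability of compatibility given $\xi$ is at most the product in Lemma \ref{chain}, with $w_i=q^{-b_i}$. Since $\Lambda_\xi\le2\,\EE[w\log w]+1$, that lemma applies when $\Lambda_\xi$ is large.

The last statement of the theorem follows because $\Lambda_\xi=p\sum_kq^{-k}(1+k\log(1/q))\mu(k)$. \qed

\medskip
\noindent{\it Proof of Theorem \ref{rough}.} Let $X_i$ and $Y_j$ be the gaps of $\cA$ and $\cB$. In this proof the constants may depend on their laws.

\medskip
\noindent{\it Sufficiency.} Assume \eqref{crit}, with $C\ge2$, and fix a large $M$. The diagonal edge entering $(i,j)$ is open if $1/M\le X_i/Y_j\le M$. The horizontal edge is open if $X_i\le M$, and the vertical edge is open if $Y_j\le M$.

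Given an infinite open permitted path, relate $X_1+\dots+X_i$ to $Y_1+\dots+Y_j$ whenever $(i,j)$ is on the path. On any stretch of the path, the number of horizontal edges exceeds the number of diagonal ones by at most one, and the same holds for vertical edges. So \eqref{ri} holds with the constant $2M$. By Theorem \ref{main}, it suffices to show that $\Lambda\to0$ as $M\to\infty$.

Put $g_k=G(C^k)$ and $l_k=\log(1/g_k)$. Repeated use of \eqref{crit} gives, for large $k$,
\[
g_{k+2}\le g_k/l_k^2,\qquad F(C^{k+3})\le g_k/l_k^3 .
\]
In particular $l_k\ge ck$. If $C^{k+3}\le X_i<C^{k+4}$, with $k$ and $M$ large, then every $Y_j\in[C^k,C^{k+2})$ opens the diagonal edge, and so $W_i\le4/g_k$. Now
\[
\sum_kF(C^{k+3})\,\frac4{g_k}\log\frac4{g_k}\le C'\sum_kl_k^{-2}<\infty,
\]
where $k$ runs over the large integers. Since $W_0\to1$ pointwise, dominated convergence gives $\EE[W_0\log W_0]\to0$. The same argument applies to $W_0'$.

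\medskip
\noindent{\it Necessity.} Suppose that the sets are roughly isometric with positive probability. Then, for some integer $C$, the following event $\mathcal R$ has positive probability: there is a relation as in \eqref{ri} that contains $(0,0)$. Related points will be called partners.

We first show that
\begin{equation}\label{small}
F(2Ct)=o(G(t)),\qquad G(2Ct)=o(F(t)).
\end{equation}
Let $N_X(t)$ and $N_Y(t)$ be the indices of the first gaps of length at least $t$. Points at distance less than $t$ have partners at distance less than $2Ct$, and each point has at most $C+1$ partners. So on $\mathcal R$ we have $N_Y(t)\le(C+1)N_X(2Ct)$ for all $t\ge1$.

Suppose that $F(2Ct_k)\ge\epsilon G(t_k)$ along a sequence $t_k\to\infty$. The two indices are independent geometric variables, so the inequality fails at $t_k$ with probability bounded away from zero. Its failure for infinitely many $k$ is an exchangeable event. By the Hewitt--Savage law this event is almost sure, which is a contradiction. This proves \eqref{small}.

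It follows that $F(4C^2t)=o(F(t))$, and likewise for $G$. Thus both tails decay faster than any power. In particular $\bar x=\EE X_1<\infty$.

Put $K=10C^4$. We claim that the following holds on $\mathcal R$ for $t\ge1$.

\medskip
\noindent$(*)$ {\it If a gap of $\cA$ of length at least $Kt$ has left endpoint $x$, and $y\ge Kt$ is a partner of $x$, then a gap of $\cB$ of length at least $t$ has an endpoint within distance $Kt$ of $y$.}
\medskip

If not, we can walk along $\cB$ from $y$ in each direction, with steps shorter than $t$, up to distance $Kt-t$. The partners start at $x$ and move by less than $2Ct$ at each step, so they never cross the gap. They end at distance at least $8C^3t$ to the left of $x$. Hence each of the two walks has a point with a partner in $(x-8C^3t-2Ct,\,x-8C^3t]$. By \eqref{ri} these two points are within $3C^2t$ of each other. But they lie on opposite sides of $y$, each at distance at least $7C^2t$ from it. This proves $(*)$.

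Now fix a large $t$, and put
\[
g=G(t),\qquad K'=4C^2K,\qquad d_0=10C^2K't .
\]
By \eqref{small}, $F(Kt)\le g$ and $F(K't)\le F(Kt)/2$. Let $A\ge4$ be a constant, depending only on $C$ and $\bar x$, to be chosen below. Let $T$ be the first index with $X_T\ge Kt$, stopped at $\lfloor1/(Ag)\rfloor$. Put $\Theta=1/(AgT)$ on the event
\[
Kt\le X_T<K't,\qquad T\ge d_0,\qquad X_1+\dots+X_{T-1}\le2\bar xT,
\]
and $\Theta=0$ otherwise. For $d_0\le d\le1/(Ag)$, this event occurs with $T=d$ with probability at least $(1/2-dg)F(Kt)/2\ge F(Kt)/8$. Since $g$ decays faster than any power of $t$, summing over $d$ gives
\begin{equation}\label{theta}
\EE\Theta\ge\frac{F(Kt)\log(1/g)}{16Ag}.
\end{equation}

Consider $m$ consecutive links with positive values, starting after a large index $N$. Let $x_k$ be the left endpoint of the last gap of the $k$-th link. On $\mathcal R$, choose partners $y_k$. By $(*)$ there is a gap of $\cB$ of length at least $t$ near each $y_k$; call its index $j_k$.

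The indices $j_k$ are distinct. Otherwise, since $|x_k-x_{k'}|\ge d_0$, a single gap longer than $2CK't$ would separate $y_k$ from $y_{k'}$. This is impossible, because all gaps of $\cA$ between $x_k$ and $x_{k'}$ are shorter than $K't$.

Next, $x_k-x_{k-1}\le(1+2\bar x)T_k$ for $k\ge2$. So, for a suitable $A$, there are at most $AT_k$ choices for $j_k$ given $j_{k-1}$. By the law of large numbers, there are at most $C'N$ choices for $j_1$ when $N$ is large. Therefore
\[
\PP(\mathcal R\mid X)\le C'Ng\prod_{k=2}^m(AT_kg)\le\frac{C'N}{\prod_{k\le m}\Theta_k(N)} .
\]
Since $\PP(\mathcal R)>0$, Lemma \ref{links} forces $\EE\Theta\le1$. By \eqref{theta},
\[
F(Kt)\log(1/G(t))\le16A\,G(t)\qquad\text{for all large }t .
\]
Replacing $K$ by $4C^2K$ removes the factor $16A$. This is the first inequality in \eqref{crit}, and the second follows by symmetry. \qed

\begin{remark}\rm
Theorem \ref{main} also contains the theorem of G\'acs \cite{G2} that two random walks on a large complete graph can be scheduled so as never to collide. Take two sequences of uniform colours from $\{1,\dots,M\}$, and divide the colours into low and high halves. Assume that the first sequence starts with a low colour. Cut it before each low colour, and cut the second sequence after each high colour. This gives i.i.d.\ letters.

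The diagonal edge is open if the two letters can be scheduled from their first colours to their last ones. Such schedules can be concatenated, since the first token can always step to the low colour that begins its next letter while the second rests on a high colour. The horizontal edge is open if the last colour of $Y_j$ does not occur in $X_i$, and the vertical edge is defined symmetrically.

Any letter can be scheduled against a proportion $1-O(1/M)$ of the two-colour letters of the other sequence. So the weights are uniformly bounded, and they tend to $1$ in probability as $M\to\infty$. Hence $\Lambda\to0$.
\end{remark}

\section{Appendix. Proof of Lemmas \ref{steer} and \ref{links}}

\noindent{\it Proof of Lemma \ref{steer}.} (a) Put $r=\mu\ell$ and $d=\alpha-f(t)$. At time $t(z)+s$, with $0\le s\le\ell$, we have
\begin{align*}
d(z)-s&<d<d(z)+r-50\mu s&&\text{on the steep guide of }z,\\
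d(z)-r+50\mu s&<d<d(z)+s&&\text{on the flat guide of }z.
\end{align*}
Start on the steep guide of the point with $t=t_0$ and $d=0$. It reaches $d=-4r$ within time $\ell/2$, for the first time at a point $z'$ say. At time $t(z')$ the flat guide of $z'$ has the smaller value of $\alpha$. At time $t(z')+2r$ it has the larger value, because $\alpha$ varies by less than $r$ on the steep guide. So we can switch to the flat guide within time $2r$, and until then $d\ge-7r$.

The flat guide first reaches $d=4r$ after a time between $8r$ and $\ell/2$, hence after the switch. At that point we switch to a steep guide in the same way, and we continue alternately up to time $t_1$. Throughout, $|d|\le7r$.

(b) Let $\alpha_0$ be the value of $\alpha$ at $\pi(s)$. If $\alpha$ increases along $\pi$ by at most $\ell/2$, take $f(s)=\alpha_0-\ell/8$ and slope $3/4$. Otherwise take $f(s)=\alpha_0+\ell/8$ and slope $1/4$. In both cases the graph of $f$ starts and ends on opposite sides of $\pi$, with a margin of at least $\ell/8$. \qed

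\medskip
\noindent{\it Proof of Lemma \ref{links}.} Let $\varrho=\EE\Theta>1$ and $T\le D$. Tilt the law of a link by the density $\Theta/\varrho$, and let $l$ be the mean of $\log\Theta$ under the tilted law. Fix $\epsilon>0$ with $2\epsilon<\log\varrho$.

By the law of large numbers under the tilted law, for large $m$ the event
\[
\Big|\sum_{k\le m}\log\Theta_k(N)-ml\Big|\le\epsilon m
\]
has original probability at least $\pi_m=\frac12\varrho^me^{-m(l+\epsilon)}$. It depends only on the $mD$ terms that follow the $N$-th. Try the values $N=imD$ for $1\le i\le\lceil m/\pi_m\rceil$. These trials are independent, so they all fail with probability at most $e^{-m}$.

By the Borel--Cantelli lemma, almost surely one of them succeeds for every large $m$. For the successful $N$ we have $m\le N\le2m^2D/\pi_m$, and
\[
\frac1N\prod_{k\le m}\Theta_k(N)\ge\frac{\varrho^me^{-2\epsilon m}}{4m^2D}.
\]
The right side tends to infinity with $m$. \qed

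\end{document}
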